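\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Wa}{\dot W}
\newcommand{\WW}{\mathsf W}
\newcommand{\HH}{\mathsf H}
\newcommand{\hdd}{\ddot{\mathsf H}}
\newcommand{\TT}{\mathsf T}
\newcommand{\hh}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\CC}{\mathcal C}
\newcommand{\NN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\dd}{\mathfrak d}
\newcommand{\al}{\mathfrak a}
\newcommand{\LL}{\mathfrak L}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\st}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\par\smallskip\noindent{\sl Proof.}\ }
\newcommand{\sq}{\hfill$\square$\par\medskip}

\begin{document}

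\begin{center}
{\LARGE\bf Simple modules of double-affine Hecke algebras\\[2mm]
with unequal parameters}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Baranovsky, Evens and Ginzburg labelled the simple objects in a BGG-type
category of $\hh[W]$-modules by semistable $G$-bundles on $\C^*/q^\Z$,
equipped with a representation of a component group. The algebra $\hh[W]$
is the double-affine Hecke algebra at $t=1$. We extend the classification
to all values of the Hecke parameters $t$. They may be unequal, non-real or
roots of unity, and all types are allowed, including $C^\vee C_n$. We assume
only that $q$ is not a root of unity. The simple modules always inject into
the set of labels for $t=1$, with explicit blocks and unitriangular
decomposition matrices. Every label occurs if and only if certain finite
Hecke algebras are semisimple. The same result is proved for affine Hecke
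algebras with arbitrary complex parameters.
\end{abstract}

\centerline{\sf Table of Contents}
\begin{center}{\footnotesize
\begin{tabular}{ll}
1. & {\bf Introduction}\\
2. & {\bf Cherednik algebras with unequal parameters}\\
3. & {\bf Operators with prescribed zeros}\\
4. & {\bf Tempered modules}\\
5. & {\bf Truncation functors}\\
6. & {\bf Blocks of the Cherednik algebra}\\
7. & {\bf Simple modules and $G$-bundles}\\
8. & {\bf Appendix: Global dimension of affine Hecke algebras}
\end{tabular}}
\end{center}

\section{Introduction.}

Let $G$ be a simply-connected semisimple group with Weyl group $W$, and let
$\hh$ be the associated quantum torus with parameter $q$. By
[BEG, Theorem 5.5], the simple objects in a BGG-type category of
$\hh[W]$-modules correspond to pairs $(P,\alpha)$. Here $P$ is a semistable
$G$-bundle on $\C^*/q^\Z$, and $\alpha$ is an admissible representation of
the component group of $Aut\,P$. The algebra $\hh[W]$ is the member $t=1$ of
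the family $\hdd_t$ of double-affine Hecke algebras. For simple $G$, the
parameter $t$ consists of up to five non-zero complex numbers.

We extend this theorem to the whole family. For {\it every} $t$ we label the
simple $\hdd_t$-modules of the category by distinct pairs $(P,\alpha)$. The
weights of a module come from the semisimplification of $P$, shifted by a
monomial in $t$. All pairs occur {\it if and only if} $t$ is {\it good},
which means that certain finite Hecke subalgebras of $\hdd_t$ are semisimple.

In \S2 we define $\hdd_t$, for arbitrary lattices, and the good parameters.
In \S3 we introduce algebras $A_c$ attached to finite hyperplane arrangements
that depend on a real vector $c$. Their simple modules are classified in \S4.
In \S5 we study what happens when $c$ degenerates, and in \S6 we show that
each block of $\hdd_t$ is governed by one of these algebras.

The main result, Theorem 7.2, is proved in \S7. We move $c$ into general
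position. The classification of \S4 then no longer depends on $t$, and \S5
decides whether simple modules are lost on moving back. The analogous result
for affine Hecke algebras is Theorem 7.6.

For simple simply-connected $G$ and a single Hecke parameter, the simple
modules were classified by Vasserot [V], see also [VV], in terms of perverse
sheaves and in the spirit of [BEG, Conjecture 6.5]. Lusztig and Yun [LY]
treat degenerate algebras with the special unequal parameters that come from
cuspidal local systems. For affine Hecke algebras with equal parameters, the
classification of [KL] was extended by Xi [Xi] to all parameters that are not
roots of the Poincar\'e polynomial. For unequal parameters there are geometric
classifications in type $C$ [Ka] and in type $G_2$ [An], under restrictions
on the parameters. Solleveld [So, Theorem 6.12] gives a bijection with the
case $t=1$ for real parameters $\geq1$, under a further condition in type
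$F_4$. The semisimplicity condition of Theorem 7.6 also appears in He's recent
criterion [He] for injectivity of the trace map. None of these results is used
below. The sources of our methods are named where the methods appear.

\section{Cherednik algebras with unequal parameters.}

Let $E$ be a Euclidean space of dimension $l$, and $W\subset O(E)$ a finite
reflection group. Fix $W$-stable lattices $X\subset E^*$ and $Y\subset E$ of
rank $l$, such that their pairing and the inner product on $Y$ take rational
values. Put $T=\Hom(X,\C^*)$. Fix $q\in\C^*$, {\it not a root of unity}, and
a logarithm of $q$. Then $q^y\in T$ is defined for $y\in Y\otimes\Q$. The
group $\Wa=Y\rtimes W$ acts on $E$ by affine maps, and on $T$ by
$(y,w)\lambda=q^y\,w(\lambda)$. We have $\hh[W]=\C[T]\rtimes\Wa$.

The mirrors of the reflections in $\Wa$ cut $E$ into alcoves. Fix an alcove
$\al$. It determines the simple reflections, and we write $\Omega$ for its
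stabilizer.

Let $\sigma\in\Wa$ be a reflection. Write its mirror as $\psi=k$, with
$\psi\in X$ primitive and $k\in\Q$, and put $f=q^{-k}e^\psi$. Then
$\sigma(e^\chi)=e^\chi f^{-\langle\chi,\psi^\vee\rangle}$ for some
$\psi^\vee\in\Hom(X,\Z)$ with $\langle\psi,\psi^\vee\rangle=2$. If $\psi^\vee$
is primitive, the fixed locus of $\sigma$ in $T$ is $\{f=1\}$. Otherwise it is
$\{f=\pm1\}$, and we call the mirror {\it double}. Let $F$ be the set of all
these functions $f$, for both signs of $\psi$, together with the functions
$-f$ for double mirrors. For an element $f\in F$ we write $\sigma_f$, $\psi_f$
and $\bar f=\psi_f-k$ for the corresponding reflection, linear form and affine
function.

The set $I$ of $\Wa$-orbits in $F$ is finite. Let $i(f)$ be the orbit of $f$.
For a family $(t_i)$ indexed by $I$ we abbreviate $t_{i(f)}$ to $t_f$. Given
$t\in(\C^*)^I$ and a simple reflection $\sigma$, put
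$$
\TT_\sigma=(1+\sigma)\prod_{\sigma_f=\sigma,\ \bar f|_\al>0}
\frac{1-t_ff}{1-f}\;-\;1\ \in\ \C(T)\rtimes\Wa .\eqno(2.1)
$$
The {\it double-affine Hecke algebra}, or {\it Cherednik algebra}, $\hdd_t$ is
generated by $\C[T]$, $\Omega$ and the $\TT_\sigma$. This is the operator form
of the algebras of [Ch] and [Sa], and $\hdd_1=\hh[W]$. Let $\MM_t$ be the
category of finitely generated $\hdd_t$-modules on which $\C[T]$ acts locally
finitely.

Let $p\in\bar\al$. The stabilizer $\Wa_p$ is finite. It is generated by
$\Omega_p$ and the simple reflections fixing $p$. Let $\HH_{t,p}$ be generated
by $\C[T]$, $\Omega_p$ and the corresponding $\TT_\sigma$. Move the origin of
$T$ to $q^y$, for a rational fixed point $y$ of $\Wa_p$. Then
[Lu, \S3 and Proposition 5.2] identifies $\HH_{t,p}$ with the crossed product
of $\Omega_p$ and an affine Hecke algebra. The latter has lattice $X$ and
roots $\psi_f$, for $\sigma_f\in\Wa_p$.

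In its Iwahori--Matsumoto presentation this affine Hecke algebra is
$\HH'\rtimes\Omega'$, where $\HH'$ is the Hecke algebra of an affine Coxeter
group, with quadratic relations $(\TT-\tau)(\TT+1)=0$. For a mirror that is
not double, $\tau=t_f$. A double mirror belongs to a component of type
$\tilde C_n$, $n\geq1$, whose end nodes have parameters $t_ft_{-f}$ and
$t_f/t_{-f}$. The subalgebras of $\HH'$ attached to finite parabolic subgroups
will be called the {\it finite Hecke subalgebras} of $\HH_{t,p}$.

In particular the $\TT_\sigma$ satisfy the quadratic, braid and Bernstein
relations. Hence $\TT_g$ is defined for $g\in\Wa$, and
$$
\hdd_t=\bigoplus\nolimits_{g\in\Wa}\TT_g\,\C[T].\eqno(2.2)
$$
The sum is direct because $\TT_g$ is a non-zero multiple of $g$ plus terms
that are lower in the Bruhat order.

\st{Definition 2.3.} The parameter $t$ is {\it good} if the finite Hecke
subalgebras of $\HH_{t,p}$ are semisimple for all $p\in\bar\al$.

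\medskip
This is a Zariski open condition. It holds whenever all $t_i$ are positive.

\st{Examples 2.4.} Let $T$ be a maximal torus of a simple simply-connected
group $G$, and let $Y=X_*(T)$.

1) If $G$ is simply laced of rank $\geq2$, there is one parameter. It is good
if and only if $\sum_{w\in W}t^{\ell(w)}\neq0$. Indeed, this is the
semisimplicity criterion for the Hecke algebra of $W$ [GU]. The other groups
involved are reflection subgroups of $W$, and their Poincar\'e polynomials
divide that of $W$.

2) If $G=Sp_{2n}$, we get type $C^\vee C_n$. There is a parameter $t_0$ for
the roots $\pm\epsilon_i\pm\epsilon_j$. There are parameters $t_1,t_2$ for
the functions $\pm q^ke^{\epsilon_i}$, $k\in\Z$, and $t_3,t_4$ for
$\pm q^{k+1/2}e^{\epsilon_i}$. By the semisimplicity criterion in type $B_n$
[Ar], $t$ is good if and only if
$$
\prod_{m=1}^n(1+t_0+\dots+t_0^{m-1})\prod_{|j|<n}(Q+t_0^j)\neq0
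\quad\mbox{for }\ Q=t_1t_2,\ t_1/t_2,\ t_3t_4,\ t_3/t_4 .
$$

\section{Operators with prescribed zeros.}

The categories in this section are algebraic versions of those in [Sau], [We]
and [Li]. We define them by vanishing conditions, following the idea of [GKV].

\st{Definition 3.1.} A {\it datum} $\dd=(\Gamma,\Phi,\Psi)$ consists of:

$\bullet$ a finite group $\Gamma\subset O(E)$;

$\bullet$ a finite $\Gamma$-stable set $\Phi\subset E^*\setminus0$, such that
$\Phi\cap\R\alpha=\{\pm\alpha\}$ and $s_\alpha\in\Gamma$ for all
$\alpha\in\Phi$;

$\bullet$ a finite $\Gamma$-stable set $\Psi\subset(E^*\setminus0)\times I$,
whose elements we write as $f=(\psi_f,i(f))$.

\medskip
Let $R$ be the ring of formal functions at $0\in E\otimes\C$, and $K$ its field
of fractions. Put $\tilde R=R[[r_i:i\in I]]$, with $\Gamma$ fixing the $r_i$.
For $S\subset\Psi$ set
$$
e(S)=\prod\nolimits_{f\in S}\psi_f,\qquad
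\tilde e(S)=\prod\nolimits_{f\in S}(\psi_f+r_f).
$$
Let $\NN\subset\tilde R[\Phi^{-1}]\rtimes\Gamma$ be the ring generated by
$\tilde R$, $\Gamma$ and the Demazure operators
$\partial_\alpha=\alpha^{-1}(1-s_\alpha)=(1+s_\alpha)\alpha^{-1}$,
$\alpha\in\Phi$. For $S,S'\subset\Psi$ put
$$
\tilde\CC(S,S')=\Big\{\sum d_\gamma\gamma\in\NN\ \Big|\
d_\gamma\in\tilde e(\gamma S\setminus S')\,\tilde R[\Phi^{-1}]
\mbox{ for all }\gamma\Big\}.\eqno(3.2)
$$
Let $\CC(S,S')\subset K\rtimes\Gamma$ be the image of this set under
$r_i\mapsto0$. We have
$\gamma\delta S\setminus S''\subset
\gamma(\delta S\setminus S')\cup(\gamma S'\setminus S'')$.
Hence these spaces are the morphisms of a category $\CC$, whose objects are
the subsets of $\Psi$. Each $\gamma\in\Gamma$ is an isomorphism
$S\to\gamma S$.

Now fix $c\in\R^I$. The {\it walls} are the root hyperplanes $\alpha=0$,
$\alpha\in\Phi$, and the hyperplanes $\psi_f=c_f$, $f\in\Psi$. A point on no
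wall is {\it generic}, and the components of the set of generic points are the
{\it chambers}. For generic $\eta$ put
$$
S(\eta)=S_c(\eta)=\{f\in\Psi\mid\psi_f(\eta)>c_f\}.
$$
Let $\cS_c=\cS_c(\dd)$ be the set of subsets obtained in this way, and put
$$
A_c=A_c(\dd)=\bigoplus\nolimits_{S,S'\in\cS_c}\CC(S,S').
$$
Thus $c$ selects objects of $\CC$, but the morphisms do not depend on it. An
$A_c$-module $M$ is a family of vector spaces $M(S)$, $S\in\cS_c$, acted on by
the morphisms.

For generic $\eta,\eta'$, let $\ell(\eta,\eta')$ be the number of root
hyperplanes separating them, and put
$$
j(\eta,\eta')=e\big(S(\eta)\setminus S(\eta')\big)\Big/
\prod\nolimits_{\alpha(\eta)>0>\alpha(\eta')}\alpha .
$$
Call a path from $\eta$ to $\eta'$ {\it taut} if it crosses the walls one at a
time, and each at most once. A small perturbation of the segment is taut. To a
crossing from a chamber with set $S$ to one with set $S'$ we attach a morphism
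$S\to S'$:

$\bullet$ $e(S\setminus S')$, if the wall is not a root hyperplane;

$\bullet$ $\partial_\alpha\,e(S\setminus S')$, if we pass from $\alpha>0$ to
$\alpha<0$.

\noindent
In the second case $S'=s_\alpha S$. So in both cases the same expression with
$\tilde e$ satisfies (3.2). Let $b(\eta\to\eta')$ be the composition of these
morphisms along some taut path.

\st{Lemma 3.3.} {\it Let $S=S(\eta)$ and $S'=S(\eta')$. Put
$b_\gamma=b(\gamma\eta\to\eta')\,\gamma$, for any choice of taut paths.

{\rm(i)} The element $b_\gamma$ equals $j(\gamma\eta,\eta')\,\gamma$ plus a
$K$-linear combination of elements $\delta\in\Gamma$ with
$\ell(\delta\eta,\eta')<\ell(\gamma\eta,\eta')$.

{\rm(ii)} The $b_\gamma$, $\gamma\in\Gamma$, form a basis of $\CC(S,S')$ as a
left and as a right $R$-module.

{\rm(iii)} Let $\sum d_\gamma\gamma\in\CC(S,S')$. If $\gamma$ maximizes
$\ell(\gamma\eta,\eta')$ subject to $d_\gamma\neq0$, then
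$d_\gamma\in R\,j(\gamma\eta,\eta')$.}

\pf We first work over $\tilde R$, with $\tilde e$ in place of $e$. For (i) we
may take $\gamma=1$. Expand each $\partial_\alpha$ as
$\alpha^{-1}-\alpha^{-1}s_\alpha$. Taking the first term every time gives
$j(\eta,\eta')$, because no wall is crossed twice. Taking the second term
$k\geq1$ times gives a multiple of some $\delta\in\Gamma$. Folding the path in
these $k$ hyperplanes shows that
$\ell(\delta\eta,\eta')\leq\ell(\eta,\eta')-k$.

If $\Psi=\emptyset$, the $b_\gamma$ are, up to sign, the products
$\partial_w\omega$. Here $w$ runs over the group generated by the $s_\alpha$,
and $\omega\in\Gamma$ carries the chamber of $\eta$ to that of $\eta'$. These
products form the standard $\tilde R$-basis of the nil-Hecke ring $\NN$ [KK].

Return to general $\Psi$. Let $D=\sum d_\gamma\gamma\in\tilde\CC(S,S')$, and
let $\gamma$ be maximal as in (iii). By the case $\Psi=\emptyset$, the product
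of $d_\gamma$ with the denominator of $j(\gamma\eta,\eta')$ lies in
$\tilde R$. This product is divisible by $\tilde e(\gamma S\setminus S')$, by
(3.2) and because each $\psi_f+r_f$ is coprime to the roots. Subtracting a
multiple of $b_\gamma$ therefore removes $\gamma$ from $D$, and introduces only
terms with smaller $\ell$. By induction the $b_\gamma$ span $\tilde\CC(S,S')$,
on either side.

Now put $r_i=0$. The $b_\gamma$ span $\CC(S,S')$, and the coefficients $j$
remain non-zero. So (ii) and (iii) follow from (i).\sq

In particular $A_c$ is finite over the complete local central subring
$R^\Gamma$. It has finitely many simple modules, all finite-dimensional. Its
left and right global dimensions both equal the maximum of the projective
dimensions of these modules.

Let $\dd'=(\Gamma',\Phi',\Psi')$ be a datum contained componentwise in $\dd$,
with category $\CC'$. By (3.2), any $\Gamma'$-stable set
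$S^+\subset\Psi\setminus\Psi'$ gives a functor
$$
\iota:\CC'\to\CC,\qquad S\mapsto S\cup S^+,\eqno(3.4)
$$
which is the inclusion on morphisms. Say that a convex open $\Gamma'$-stable
set $U\subset E$ {\it isolates} $\dd'$ if it meets every chamber of $\dd'$, and
meets no wall coming from $\Phi\setminus\Phi'$ or $\Psi\setminus\Psi'$. In
this case take $S^+=\{f\notin\Psi'\mid\psi_f>c_f\mbox{ on }U\}$. Then $\iota$
maps $\cS_c(\dd')$ into $\cS_c(\dd)$. We get a functor $\Res$ from
$A_c(\dd)$-modules to $A_c(\dd')$-modules, with a left adjoint $\Ind$.

\st{Lemma 3.5.} {\it The functors $\Ind$ and $\Res$ are exact and preserve
projective modules, and
$$
(\Ind N)(S)\cong\bigoplus\nolimits_{\gamma\in\Gamma/\Gamma'}
N(\gamma^{-1}S\cap\Psi').
$$
If $S=\iota S_1$, the adjunction map identifies $N(S_1)$ with the summand
$\gamma=1$.}

\pf Let $S=S(\eta)$. For each coset representative $\gamma$, choose a generic
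$\zeta_\gamma\in U$ in the same chamber of $\dd'$ as $\gamma^{-1}\eta$. If
$\eta\in U$, take $\zeta_1=\eta$. Put
$a_\gamma=\gamma\,b(\zeta_\gamma\to\gamma^{-1}\eta)$.

A taut path inside $U$ crosses only walls of $\dd'$, and a taut path from
$\zeta_\gamma$ to $\gamma^{-1}\eta$ crosses none of them. Their concatenation
is therefore taut. Lemma 3.3(ii), applied to $\dd$ and to $\dd'$, gives
$$
\CC(\iota S_1,S)=\bigoplus\nolimits_{\gamma\in\Gamma/\Gamma'}
a_\gamma\,\CC'(S_1,\gamma^{-1}S\cap\Psi'),\qquad S_1\in\cS_c(\dd').
$$
The $a_\gamma$ do not depend on $S_1$, so $\CC(\iota(-),S)$ is a direct sum of
representable functors. This gives the formula and the exactness of $\Ind$.
Reversing the paths shows that $\CC(S,\iota(-))$ is also a direct sum of
representable functors, so $\Res$ preserves projectives. Finally $\Res$ is
exact, hence $\Ind$ preserves projectives.\sq

\section{Tempered modules.}

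We classify the simple $A_c$-modules by a nearest point argument. It is
modelled on the Langlands classification, cf.\ [Ev], and on the Kirwan--Ness
stratification; see [We, \S2.6] for a related use of the latter.

The {\it support} of an $A_c$-module $M$ is the closure of the set of generic
$\eta$ with $M(S(\eta))\neq0$. It is a $\Gamma$-stable finite union of
polyhedra. For $x\in E$ define the {\it local datum}
$$
\dd_x=(\Gamma_x,\Phi_x,\Psi_x),\qquad
\Phi_x=\{\alpha\mid\alpha(x)=0\},\quad \Psi_x=\{f\mid\psi_f(x)=c_f\},
$$
where $\Gamma_x$ is the stabilizer of $x$. A small ball around $x$ isolates
$\dd_x$. Write $\Ind_x$ and $\Res_x$ for the resulting functors. The support
of an $A_c(\dd_x)$-module is a union of closed convex cones with vertex $x$.

\st{Definition 4.1.} An $A_c(\dd_x)$-module is {\it tempered at $x$} if its
support has no point of norm less than $|x|$. A {\it Langlands pair}
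$(x,\pi)$ consists of a point $x\in E$ and a simple $A_c(\dd_x)$-module $\pi$
tempered at $x$. Its {\it standard module} is $M(x,\pi)=\Ind_x\pi$.

\st{Theorem 4.2.} {\it Each $M(x,\pi)$ has a unique simple quotient
$L(x,\pi)$, and $\Res_xL(x,\pi)=\pi$. The map $(x,\pi)\mapsto L(x,\pi)$ is a
bijection from $\Gamma$-orbits of Langlands pairs to simple $A_c$-modules.
All other composition factors $L(x',\pi')$ of $M(x,\pi)$ have $|x'|>|x|$.}

\pf A closed convex set has a unique point nearest to $0$. So $x$ is the only
point of $\supp\pi$ of norm $\leq|x|$. By Lemma 3.5,
$\supp M(x,\pi)=\Gamma\cdot\supp\pi$, and the points of least norm in this set
form the orbit $\Gamma x$. If $\gamma\notin\Gamma_x$, then $\gamma^{-1}x$ lies
outside the closed set $\supp\pi$. Hence, for $\eta$ near $x$, only the summand
$\gamma=1$ contributes to $M(x,\pi)(S(\eta))$. Thus $\Res_xM(x,\pi)=\pi$.

The module $\pi$ is simple and generates $M(x,\pi)$. So a submodule is proper
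if and only if $\Res_x$ kills it. There is therefore a largest proper
submodule $N$, and the quotient $L(x,\pi)$ restricts to $\pi$. The support of
$N$ misses $\Gamma x$, so all its points have norm $>|x|$. The module
$L(x,\pi)$ determines $\Gamma x$, as the set of points of least norm in its
support. It then determines $\pi$ by restriction. Conjugate pairs give
isomorphic modules, because the elements of $\Gamma$ are isomorphisms in $\CC$.

It remains to show that every simple module $L$ arises. Let $x$ be a point of
least norm in $\supp L$. Then $\Res_xL\neq0$, and its support agrees with
$\supp L$ near $x$. Suppose this support contained a point $\eta$ with
$|\eta|<|x|$. Then the points of the segment $(x,\eta]$ near $x$ would lie in
$\supp L$ and have norm $<|x|$, which is impossible. So $\Res_xL$ is tempered
at $x$. Any simple submodule $\pi$ of it gives a surjection $M(x,\pi)\to L$.\sq

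\st{Corollary 4.3.} {\it The algebra $A_c$ has finite global dimension if and
only if, for each Langlands pair $(x,\pi)$, the module $\pi$ has finite
projective dimension over $A_c(\dd_x)$.}

\pf Necessity follows from $\pi=\Res_xL(x,\pi)$ and Lemma 3.5. Conversely, if
the condition holds, all $M(x,\pi)$ have finite projective dimension by Lemma
3.5. Then so do all $L(x,\pi)$, by descending induction on $|x|$.\sq

\section{Truncation functors.}

If $\cS_{c^0}\subset\cS_c$, then $A_{c^0}=\mathbf eA_c\mathbf e$ for an
idempotent $\mathbf e$. We call $M\mapsto\mathbf eM$ the {\it truncation} from
$A_c$ to $A_{c^0}$. It is exact, and it maps the simple modules that it does
not kill bijectively onto the simple $A_{c^0}$-modules. It is an equivalence if
and only if it kills no simple module. This holds if and only if each
$S\in\cS_c$ is a retract of a finite direct sum of objects of $\cS_{c^0}$.

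We always have $\cS_0\subset\cS_c$, since $S_c(N\xi)=S_0(\xi)$ for $N\gg0$. For
$S\in\cS_c$ consider the right $A_0$-module
$P_S=\bigoplus_{S_0\in\cS_0}\CC(S_0,S)$. The next lemma is a double centralizer
property, cf.\ the Knizhnik--Zamolodchikov functor of [Li].

\st{Lemma 5.1.} {\it For $S,S'\in\cS_c$ the map
$\CC(S,S')\to\Hom_{A_0}(P_S,P_{S'})$ is bijective.}

\pf After tensoring with the fraction field of $R^\Gamma$, each space of
morphisms becomes $K\rtimes\Gamma$. So a homomorphism $P_S\to P_{S'}$ is left
multiplication by a unique $D=\sum d_\gamma\gamma\in K\rtimes\Gamma$. We must
show that $D\in\CC(S,S')$.

Write $S=S(\eta)$ and $S'=S(\eta')$. Perturbing $\eta'$, we may assume that no
$\alpha$ and no $\psi_f$ vanishes on any vector $\gamma\eta-\eta'$. Let $\gamma$
maximize $\ell(\gamma\eta,\eta')$ subject to $d_\gamma\neq0$. Put
$\zeta=\gamma\eta+N(\gamma\eta-\eta')$ with $N\gg0$, and
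$\zeta_0=\gamma^{-1}\zeta$. Then $S(\zeta_0)\in\cS_0$. Since $\gamma\eta$ lies
on the segment from $\zeta$ to $\eta'$,
$$
\ell(\zeta,\eta')=\ell(\zeta,\gamma\eta)+\ell(\gamma\eta,\eta'),\qquad
j(\zeta,\eta')=j(\zeta,\gamma\eta)\,j(\gamma\eta,\eta').
$$
Let $b=b(\zeta_0\to\eta)$, so that $Db\in\CC(S(\zeta_0),S')$. If $\gamma'$
occurs in $D$ and $\delta$ occurs in $b$, then
$$
\ell(\gamma'\delta\zeta_0,\eta')\leq
\ell(\delta\zeta_0,\eta)+\ell(\gamma'\eta,\eta')\leq\ell(\zeta,\eta').
$$
By Lemma 3.3(i), the second inequality is strict unless $\delta=1$. Hence
$\gamma$ is a maximal term of $Db$, with coefficient
$d_\gamma\,j(\zeta,\gamma\eta)$. Lemma 3.3(iii) now gives
$d_\gamma\in R\,j(\gamma\eta,\eta')$. Subtract the corresponding multiple of
$b_\gamma$ from $D$ and proceed by induction.\sq

\st{Proposition 5.2.} {\it If $A_0$ has global dimension at most $l$, then
truncation from $A_c$ to $A_0$ is an equivalence for every $c$.}

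\pf By Lemma 3.3, $P_S$ is free of finite rank over $R$. So a system of
parameters $z_1,\dots,z_l$ of $R^\Gamma$ is a regular sequence on $P_S$. The
$z_i$ are central and lie in the radical of $A_0$. Dividing by each of them in
turn therefore raises the projective dimension by one. The final quotient has
projective dimension $\leq l$, so $P_S$ is projective. It is thus a summand of
a finite sum of modules $P_{S_0}$ with $S_0\in\cS_0$. By Lemma 5.1, $S$ is a
retract of the corresponding sum of objects.\sq

\st{Proposition 5.3.} {\it Put $c^\varepsilon=c^0+\varepsilon(c-c^0)$, and
assume that $\cS_{c^\varepsilon}=\cS_c$ for $0<\varepsilon\leq1$. Then
$\cS_{c^0}\subset\cS_c$, and the following are equivalent.

{\rm(i)} Truncation from $A_c(\dd)$ to $A_{c^0}(\dd)$ is an equivalence.

{\rm(ii)} For each $x\in E$, truncation from $A_c(\dd_x)$ to $A_{c^0}(\dd_x)$
is an equivalence. Here the local datum $\dd_x$ is formed with respect to
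$c^0$.}

\pf The inclusion holds because strict inequalities survive small
perturbations. Note that $\cS_c(\dd_x)=\{S\cap\Psi_x\mid S\in\cS_c\}$, and
likewise for $c^\varepsilon$ and $c^0$.

Assume (ii), and let $S\in\cS_c$. Consider the system $\psi_f\geq c'_f$ for
$f\in S$, $\ \psi_f\leq c'_f$ for $f\notin S$. The set of $c'$ for which it has
a solution is a projection of a polyhedral cone, so it is closed. It contains
all $c^\varepsilon$ with $0<\varepsilon\leq1$, hence also $c^0$. Let $x$ be a
solution for $c^0$. Use (3.4) for $\dd_x$, with
$S^+=\{f\mid\psi_f(x)>c^0_f\}$. Then $S=\iota(S\cap\Psi_x)$. By (ii),
$S\cap\Psi_x$ is a retract of a sum of objects of $\cS_{c^0}(\dd_x)$, and
$\iota$ maps these objects into $\cS_{c^0}(\dd)$. This proves (i).

Conversely, suppose that truncation kills an $A_c(\dd_x)$-module $N\neq0$. Let
$U$ be a ball around $x$ whose closure meets only those walls for $c^0$ that
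pass through $x$. The walls of $\dd_x$ for $c^\varepsilon$ are obtained from its
walls for $c$ by the homothety with centre $x$ and ratio $\varepsilon$. So $U$
isolates $\dd_x$ for $c^\varepsilon$ when $\varepsilon$ is small. Replacing $c$
by $c^\varepsilon$ changes neither algebra. By Lemma 3.5, $\Ind N$ is non-zero.
It vanishes on each $S\in\cS_{c^0}(\dd)$, because
$\gamma^{-1}S\cap\Psi_x\in\cS_{c^0}(\dd_x)$. So (i) fails.\sq

\section{Blocks of the Cherednik algebra.}

Since $q$ is not a root of unity, we can fix a homomorphism $v:\C^*\to\R$ with
$v(q)=1$. If $|q|\neq1$, one may take $v(z)=\log|z|/\log|q|$. It induces a
$\Wa$-equivariant map $v:T\to E$. Put $c^0=v(t)\in\R^I$.

We treat two cases together. Let $(\WW,\HH)$ be either $(\Wa,\hdd_t)$ or
$(\Wa_p,\HH_{t,p})$. In the second case only the mirrors through $p$ are used,
$\al$ stands for the component of their complement that contains the alcove,
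and $\Omega$ stands for $\Omega_p$. For $\lambda\in T$ define a datum
$\dd(\WW,t,\lambda)$ by
$$
\Gamma=\WW_\lambda,\qquad\Phi=\{\psi_f\mid f(\lambda)=1\},\qquad
\Psi=\{f\mid t_ff(\lambda)=1\}.\eqno(6.1)
$$
Here $f$ runs over the elements of $F$ with $\sigma_f\in\WW$. An element
$f\in\Psi$ is determined by $(\psi_f,i(f))$, and we identify the two. The
lattice $Y$ acts freely on $T$, so taking linear parts embeds $\Gamma$ in $W$.

For $g\in\WW$ put $S_g=\{f\in\Psi\mid\bar f>0\mbox{ on }g^{-1}\al\}$. We have
$$
\bar f\big(v(\lambda)+\eta\big)=\psi_f(\eta)+v(f(\lambda)).
$$
So, after moving the origin of $E$ to the $\Gamma$-fixed point $v(\lambda)$,
each wall of the datum for $c^0$ is a mirror. This has three consequences.

$\bullet$ $\cS_{c^0}=\{S_g\mid g\in\WW\}$.

$\bullet$ If $\WW=\Wa_p$, all walls have a common point, so $A_{c^0}=A_0$.

$\bullet$ The local data for $c^0$ are given by
$$
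\dd(\Wa,t,\lambda)_x=\dd(\Wa_p,t,\lambda),\qquad p=v(\lambda)+x .\eqno(6.2)
$$
After conjugating $(\lambda,p)$ by $\Wa$ we may assume here that $p\in\bar\al$.

The following localization argument goes back to [Lu]; cf.\ [Li] for degenerate
double-affine Hecke algebras.

\st{Proposition 6.3.} {\it Let $\dd=\dd(\WW,t,\lambda)$.

{\rm(i)} The category of finitely generated, $\C[T]$-locally finite
$\HH$-modules with all weights in $\WW\lambda$ is equivalent to the category of
finite-dimensional $A_{c^0}(\dd)$-modules $M$. The generalized weight space at
$g\lambda$ corresponds to $M(S_g)$.

{\rm(ii)} If $\WW=\Wa_p$, the completion of $\HH$ at the maximal ideal of
$\C[T]^\WW$ defined by $\lambda$ is Morita equivalent to $A_0(\dd)$.

{\rm(iii)} If $t=1$, then $A_0(\dd)$ is Morita equivalent to $R\rtimes\Gamma$.}

\pf For $\mu\in T$ let $R_\mu$ be the completed local ring, and $K_\mu$ its
field of fractions. By (2.2), $\HH\otimes_{\C[T]}R_\mu$ embeds in
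$\bigoplus_g gK_\mu$. It is the union of the submodules spanned by the $\TT_g$
with $g$ in a finite Bruhat-closed set. These submodules are finite over
$R_\mu$ and stable under left multiplication by $\C[T]$. So they split
according to the maximal ideals of $\C[T]$, and we get
$$
\HH\otimes_{\C[T]}R_\mu=\bigoplus\nolimits_\nu\HH(\mu,\nu),\qquad
\HH(\mu,\nu)\subset\bigoplus\nolimits_{g\mu=\nu}gK_\mu .
$$
Each $\HH(\mu,\nu)$ is an $(R_\nu,R_\mu)$-bimodule. Under multiplication these
are the morphisms of a category with object set $\WW\lambda$. It is generated
by the rings $R_\mu$ and by the components of the elements $\omega\in\Omega$
and $\TT_\sigma+1$.

A locally finite $\HH$-module with weights in $\WW\lambda$ is the same thing as
a representation of this category on which the maximal ideals of the $R_\mu$
act locally nilpotently. Indeed, $h\otimes a$ acts on the generalized weight
space at $\mu$ by $m\mapsto h(am)$. Conversely, $h$ acts by the sum of the
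components of $h\otimes1$. If $\WW$ is finite, then
$\bigoplus_{\mu,\nu}\HH(\mu,\nu)$ is the completion in (ii). If $t=1$, all
objects are isomorphic, with endomorphism ring $R_\lambda\rtimes\Gamma$. So it
suffices to prove that this category is equivalent to the full subcategory of
$\CC$ on $\cS_{c^0}$.

Identify $R_\lambda$ with $R$ by the exponential map. Index the objects by
$g\in\WW$, and embed $\HH(g\lambda,g'\lambda)$ in $K\rtimes\Gamma$ by
$D\mapsto g'^{-1}Dg$. We claim that the image is $\CC(S_g,S_{g'})$. The
generators become the elements of $R$, the morphisms
$\gamma:g\to g\gamma^{-1}$ for $\gamma\in\Gamma$, the morphisms
$1:g\to\omega g$, and the components of $\TT_\sigma+1$. To compute the last
ones, put $\sigma'=g^{-1}\sigma g$ and
$$
\varphi=\prod\frac{1-t_ff}{1-f},
$$
where the product is over all $f$ with $\sigma_f=\sigma'$ and $\bar f>0$ on
$g^{-1}\al$. In $R$, the function $1-t_ff$ is a unit times $\psi_f$ if
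$f\in\Psi$, and is a unit otherwise. There are two cases, in which $u$ denotes
a unit of $R$.

If $\sigma'\lambda\neq\lambda$, no denominator vanishes at $\lambda$, and the
mirror of $\sigma'$ is not a root hyperplane. Then
$\varphi=e(S_g\setminus S_{\sigma g})\,u$. The two components are
$\varphi:g\to g$ and $\varphi:g\to\sigma g$.

If $\sigma'\lambda=\lambda$, exactly one denominator $1-f$ vanishes at
$\lambda$. The mirror is the root hyperplane of $\alpha=\psi_f$. There is one
component. As a morphism $g\to\sigma g$ it equals
$(1+s_\alpha)\varphi=\partial_\alpha\,e(S_g\setminus S_{\sigma g})\,u$.

Thus all generators lie in $\CC$. Conversely, every wall-crossing morphism of
\S3 is a generator up to a unit, and crossing a mirror that is not a wall
contributes only a unit. So the image contains the basis of Lemma 3.3, and the
claim follows.\sq

\section{Simple modules and $G$-bundles.}

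Only finitely many sets $\Psi$ occur in (6.1). For $S\subset\Psi$, the vectors
$c$ with $S\in\cS_c$ form an open rational polyhedral cone. So we can fix
finitely many rational hyperplanes through $0\in\R^I$ such that all the sets
$\cS_c$ are constant on each component of the complement. Call these components
{\it sectors}. In each sector fix a vector $c$ whose coordinates are linearly
independent over $\Q$, and put
$$
E_c=\Big\{x\in E\ \Big|\ \langle\chi,x\rangle\in\sum\nolimits_i\Q c_i
\mbox{ for all }\chi\in X\Big\}.
$$
Given $t$, choose logarithms of the $t_i$. For $x\in E_c$ define $t^x\in T$ by
$$
e^\chi(t^x)=\prod\nolimits_it_i^{\,n_i}\qquad\mbox{if}\quad
\langle\chi,x\rangle=\sum\nolimits_in_ic_i .\eqno(7.1)
$$
The map $x\mapsto t^x$ is a $W$-equivariant homomorphism. For $s\in T$, let
$\Wa_{s,x}$ be the group of elements of $\Wa$ that fix $s$ and whose linear
part fixes $x$.

\st{Theorem 7.2.} {\it Fix a sector. To each simple object $Z$ of $\MM_1$ one
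can attach a weight $s\in T$ of $Z$, a vector $x=x(Z)\in E_c$ and a function
$m_Z:\Wa/\Wa_{s,x}\to\Z_{\geq0}$, with the following property. For every $t$
such that $v(t)$ lies in the closure of the sector, there are objects $M_t(Z)$
and $L_t(Z)$ of $\MM_t$ such that:

{\rm(i)} Each $L_t(Z)$ is simple or zero. Every simple object of $\MM_t$ is
isomorphic to $L_t(Z)$ for exactly one $Z$.

{\rm(ii)} The formal character of $M_t(Z)$ is
$\sum_{g\in\Wa/\Wa_{s,x}}m_Z(g)\,[\,g(s\,t^{-x})\,]$. Each $\Wa$-orbit in $T$
contains the point $s\,t^{-x}$ for only finitely many $Z$.

{\rm(iii)} In the Grothendieck group, $[M_t(Z)]-[L_t(Z)]$ is a sum of classes
$[L_t(Z')]$ with $|x(Z')|>|x(Z)|$.

{\rm(iv)} All the $L_t(Z)$ are non-zero if and only if $t$ is good.}

\medskip
The closures of the finitely many sectors cover $\R^I$, so the theorem applies
to every $t$. The construction below involves no choices other than $c$ and the
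logarithms of the $t_i$, apart from a representative $(s,x)$ of a $\Wa$-orbit.

Suppose that $T$ is a maximal torus of a simply-connected semisimple group $G$,
that $Y=X_*(T)$, and that $|q|<1$. Consider pairs $(P,\alpha)$, where $P$ is a
semistable $G$-bundle on $\C^*/q^\Z$ and $\alpha$ is an admissible
representation of $Aut\,P/Aut^\circ P$. Admissible means that $\alpha$ is
irreducible and occurs in the top homology of the variety of $B$-structures on
$P$, see [BEG, Definition 5.4]. By [BEG, Theorem 5.5] and its proof, these
pairs are in bijection with the simple objects of $\MM_1$. The weights of the
module form the point of $T/\Wa=(T/q^Y)/W$ given by the semisimplification of
$P$. Theorem 7.2 therefore yields the following.

\st{Corollary 7.3.} {\it For every $t$, the simple objects of $\MM_t$ are
labelled by distinct pairs $(P,\alpha)$. The weights of the module with label
$(P,\alpha)$ lie in $\Wa(s\,t^{-x})$, where $s$ represents the
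semisimplification of $P$, and $(s,x)$ depends only on $(P,\alpha)$ and the
sector. Every pair occurs if and only if $t$ is good.}

\medskip
We begin the proof of the theorem by comparing Langlands pairs for $t$ and for
$1$. Let $\WW$ be $\Wa$ or $\Wa_p$, and write
$A_c(t,\lambda)=A_c(\dd(\WW,t,\lambda))$. Let $\LL_t$ be the set of
$\WW$-orbits of triples $(\lambda,x,\pi)$, where $\lambda\in T$ and $(x,\pi)$
is a Langlands pair for $A_c(t,\lambda)$. By Theorem 4.2,
$$
\LL_t=\coprod\nolimits_{\lambda\in T/\WW}\Irr A_c(t,\lambda).
$$
In 7.4--7.6 no relation between $t$ and the sector is assumed.

\st{Lemma 7.4.} {\it For any such triple we have $x\in E_c$. The map
$(\lambda,x,\pi)\mapsto(\lambda t^x,x,\pi)$ is a bijection $\LL_t\to\LL_1$.}

\pf The support of $\pi$ contains the affine subspace
$\{\psi_f=c_f,\ f\in\Psi_x\}$, which passes through $x$. Since $\pi$ is
tempered, $x$ is the orthogonal projection of $0$ to this subspace. The
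$\psi_f$ and the inner product are rational, so $x\in E_c$.

Now let $\lambda\in T$ and $x\in E_c$ be arbitrary, and put $s=\lambda t^x$. We
claim that the local data for $c$ coincide:
$$
\dd(\WW,t,\lambda)_x=\dd(\WW,1,s)_x .
$$
If the linear part of $g\in\WW$ fixes $x$, then $g(s)=g(\lambda)\,t^x$. So the
two groups agree. If $\psi_f(x)=0$, then $f(s)=f(\lambda)$ by (7.1). So the
sets $\Phi_x$ agree. If $\psi_f(x)=c_f$, then $f(s)=t_ff(\lambda)$ by (7.1). So
the sets $\Psi_x$ agree.

Being a Langlands pair depends only on $x$ and on the local datum. The map
$(\lambda,x)\mapsto(\lambda t^x,x)$ is a $\WW$-equivariant bijection of
$T\times E_c$, and the lemma follows.\sq

\st{Proposition 7.5.} {\it {\rm(i)} Truncation from $A_c(1,s)$ to $A_0(1,s)$ is
an equivalence for all $s\in T$. Hence $\LL_1$ is in bijection with the simple
$\C[T]$-locally finite modules over $\C[T]\rtimes\WW$.

{\rm(ii)} The algebra $A_c(t,\lambda)$ has finite global dimension for all $t$
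and $\lambda$.}

\pf The ring $R\rtimes\Gamma$ has global dimension $l$. So (i) follows from
Propositions 6.3 and 5.2. In particular $A_c(1,s)$ has finite global dimension.
By Corollary 4.3, all modules $\pi$ occurring in $\LL_1$ have finite projective
dimension. By Lemma 7.4, the modules occurring in $\LL_t$ are the same modules
over the same algebras. Now apply Corollary 4.3 again.\sq

For $\WW=\Wa_p$, Proposition 6.3 and truncation from $A_c(t,\lambda)$ to
$A_0(t,\lambda)$ give an injection
$$
\Irr\HH_{t,p}\hookrightarrow\LL_t\cong\LL_1\cong\Irr(\C[T]\rtimes\Wa_p).
$$

\st{Theorem 7.6.} {\it This injection is bijective if and only if the finite
Hecke subalgebras of $\HH_{t,p}$ are semisimple.}

\pf Bijectivity means that truncation from $A_c(t,\lambda)$ to
$A_0(t,\lambda)$ is an equivalence for all $\lambda$. The Ext groups between
simple $\HH_{t,p}$-modules do not change under completion at their central
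character. So, by Proposition 6.3(ii), a simple module has the same projective
dimension over $\HH_{t,p}$ as over the corresponding algebra $A_0(t,\lambda)$.

If the finite Hecke subalgebras are semisimple, each $A_0(t,\lambda)$ has
global dimension $\leq l$ by Proposition A.1 of the Appendix. Then Proposition
5.2 applies. Conversely, suppose that all truncations are equivalences. By
Proposition 7.5(ii), every simple $\HH_{t,p}$-module has finite projective
dimension. Proposition A.1 then gives semisimplicity.\sq

Every affine Hecke algebra with non-zero complex parameters has the form
$\HH_{t,0}$. To see this, take $Y=\Hom(X,\Z)$ and $0\in\bar\al$, and read off
$t$ from \S2. For a root in $2X$ with parameter $\tau$, take
$t_f=t_{-f}=\sqrt\tau$. Thus Theorem 7.6 compares the simple modules of any
affine Hecke algebra with those of $X\rtimes W$.

\st{End of proof of Theorem 7.2.} Take $\WW=\Wa$. Let $(s,x,\pi)\in\LL_1$ be the
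triple attached to $Z$ by Proposition 7.5(i). Its local datum has group
$\Wa_{s,x}$, and $\Psi_x=\{f\in F\mid f(s)=1,\ \psi_f(x)=c_f\}$. Put
$$
m_Z(g)=\dim\pi\big(\{f\in\Psi_x\mid\bar f>0\mbox{ on }g^{-1}\al\}\big).
$$
None of this involves $t$.

Now let $c^0=v(t)$ lie in the closure of the sector. The segment $(c^0,c]$ lies
in the sector, so the assumption of Proposition 5.3 holds for all our data. In
particular $\cS_{c^0}\subset\cS_c$. Put $\lambda=s\,t^{-x}$. By Lemma 7.4,
$(x,\pi)$ is a Langlands pair for $A_c(t,\lambda)$. Define $M_t(Z)$ and
$L_t(Z)$ to be the truncations of $M(x,\pi)$ and $L(x,\pi)$ to
$A_{c^0}(t,\lambda)$. They are objects of $\MM_t$ by Proposition 6.3.

As $Z$ varies, the modules $L(x,\pi)$ run once through
$\coprod_\lambda\Irr A_c(t,\lambda)$. This gives (i) and the finiteness in
(ii). Part (iii) follows from Theorem 4.2, since truncation is exact. We have
$\gamma^{-1}S_g=S_{g\gamma}$. So, by Lemma 3.5, the weight $g\lambda$ has
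multiplicity $\sum_{\gamma\in\Gamma/\Gamma_x}m_Z(g\gamma)$ in $M_t(Z)$. This is
the formula in (ii).

Finally, all $L_t(Z)$ are non-zero if and only if truncation from
$A_c(t,\lambda)$ to $A_{c^0}(t,\lambda)$ is an equivalence for all $\lambda$.
By Proposition 5.3 and (6.2), this holds if and only if truncation from $A_c$
to $A_0$ is an equivalence for every datum $\dd(\Wa_p,t,\lambda)$ with
$p\in\bar\al$ and $\lambda\in T$. By Theorem 7.6, this says that $t$ is
good.\sq

\st{Example.} Let $G=SL_2$, with the parameters $t_1,\dots,t_4$ of Example
2.4(2). The blocks are indexed by $\C^*/q^\Z$ modulo inversion. A block of
$\MM_1$ has one simple object, except at the four $2$-torsion points $s_i$,
where it has two. One of these two has $x=0$, and the other has
$\epsilon_1(x)=c_i$. So for good $t$ a block of $\MM_t$ has one simple object,
plus one for each point $s_it_i^{-1}$ that lies in it. Now let $t_2=-t_1$, with
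$t$ otherwise generic. Then $s_1t_1^{-1}=s_2t_2^{-1}$, so this block has three
labels. But its two walls coincide, and it has only two simple objects.

\st{Remarks.} 1) If $t$ is not good, then $L_t(Z)\neq0$ exactly when
$L(x,\pi)(S)\neq0$ for some $S\in\cS_{c^0}$. This is a finite condition in each
block, but we do not have a closed combinatorial form for it.

2) In Example 2.4(1), let $Q$ be the semisimple bundle given by $\lambda$. Then
$\Psi$ is the set of non-zero weights in the space of Higgs fields
$H^0(\mathfrak g_Q\otimes\mathcal L_t)$ of [BEG, \S6]. Langlands pairs play the
role that nilpotent Higgs fields with local systems play there. We have not
compared our labels with the geometric labels of [V].

\section*{Appendix: Global dimension of affine Hecke algebras.}

Let $\HH$ be an affine Hecke algebra whose lattice has rank $l$, or its crossed
product with a finite group of diagram automorphisms. The resolution in the
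following proof is due to Opdam and Solleveld [OS].

\st{Proposition A.1.} {\it The following are equivalent.

{\rm(a)} The finite Hecke subalgebras of $\HH$ are semisimple.

{\rm(b)} The algebra $\HH$ has global dimension at most $l$.

{\rm(c)} Every simple $\HH$-module has finite projective dimension.}

\pf (a)$\Rightarrow$(b). Let $\HH'\subset\HH$ be the Hecke algebra of the affine
Coxeter group $W'$, as in \S2. Its closed alcove $D$ is a product of simplices,
of dimension $l'\leq l$. For a face $\phi$ of $D$, let $\HH'_\phi$ be generated
by the simple reflections fixing $\phi$. For an $\HH'$-module $M$, form the
cellular complex with terms
$$
C_k=\bigoplus\nolimits_{\dim\phi=k}\HH'\otimes_{\HH'_\phi}M .
$$
Each summand is the direct sum of the spaces $\TT_w\otimes M$, over the minimal
coset representatives $w$. Filter by the length of $w$. The part of the
associated graded complex belonging to $w$ is $M\otimes C_\bullet(D,D_w)$, where
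$D_w$ is the union of the facets fixed by the simple reflections $\sigma$ with
$w\sigma<w$. These reflections generate a finite group, so the facets have a
common point. Thus $D_w$ is contractible for $w\neq1$, and it is empty for
$w=1$. Hence $C_\bullet$ is a resolution of $M$.

By (a) its terms are projective, so $\HH'$ has global dimension $\leq l'$. The
algebra $\HH$ is obtained from $\HH'$ by crossed products with finite groups
and with $l-l'$ copies of $\Z$. The former do not raise the global dimension,
and each of the latter raises it by at most one [MR, \S7.5].

(b)$\Rightarrow$(c) is clear.

(c)$\Rightarrow$(a). The algebra $\HH$ is finite over a finitely generated
central subalgebra. By (c), its localization at each maximal ideal of this
subalgebra has finite global dimension. For a finitely generated module, the
loci where the $n$-th syzygy is projective are open, increase with $n$, and
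cover the spectrum. So the module has finite projective dimension.

Let $B$ be a finite Hecke subalgebra and $N$ a simple $B$-module. The
Iwahori--Matsumoto basis shows that $\HH$ is free over $B$, and that $B$ is a
direct summand of $\HH$ as a $B$-bimodule. Hence $N$ is a summand of the
restriction of $\HH\otimes_BN$, and has finite projective dimension over $B$.
Since $B$ is a symmetric algebra, $N$ is projective. So $B$ is semisimple.\sq

\end{document}
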